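\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\DeclareMathOperator{\tww}{tww}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\mw}{mw}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Graphs of twin-width $t$ are $\omega^{t+1}$-colorable, and graphs of\\ bounded merge-width are polynomially $\chi$-bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\omega^{t+1}$ colors suffice to color any graph of twin-width at most $t$ and clique number $\omega$, and that $\omega^t/t!$ colors may be necessary. This determines the optimal exponent up to an additive $1$; the earlier upper and lower bounds on it were at least exponential and logarithmic in $t$, respectively. By the same method, graphs of radius-$2$ merge-width at most $k$ are $\omega^{2k}$-colorable. Hence classes of bounded merge-width are polynomially $\chi$-bounded, which answers a question of Dreier and Toru\'nczyk [STOC 2025]. Finally, we answer a question of Bonamy and Geniet by showing that bounded radius-$1$ merge-width does not imply $\chi$-boundedness.
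\end{abstract}

\section{Introduction}\label{sec:intro}

Twin-width, defined by Bonnet et al.~\cite{tww1}, measures how well a graph can be collapsed to a single vertex. Starting from singletons, one repeatedly merges two sets of vertices, and the width is the largest number of other sets to which a set is ever joined by some but not all possible edges. Classes of bounded cliquewidth and proper minor-closed classes have bounded twin-width. Dreier and Toru\'nczyk~\cite{DT} later introduced \emph{merge-width}, a family of parameters $\mw_1\leq \mw_2\leq \ldots$ indexed by a radius. A class has \emph{bounded merge-width} if each of these parameters is bounded on it. This includes all classes of bounded twin-width and all classes of bounded expansion. The definitions are recalled in Section~\ref{sec:prelim}.

This paper concerns the chromatic number $\chi$ of such graphs in terms of their clique number~$\omega$. A class is \emph{$\chi$-bounded} if $\chi$ is bounded on it by a function of $\omega$, and \emph{polynomially $\chi$-bounded} if a polynomial will do. For graphs of twin-width at most $t$, where $t\geq 3$, Bonnet et al.~\cite{tww3} proved that $\chi\leq (t+2)^{\omega-1}$. Pilipczuk and Soko\l{}owski~\cite{PS} obtained the quasi-polynomial bound $2^{\gamma_t\log^{4t+3}\omega}$. Building on their work, Bourneuf and Thomass\'e~\cite{BT} reached a polynomial bound $O(\omega^{k_t})$, which extends a theorem of Bonamy and Pilipczuk~\cite{BP} on cliquewidth. The exponent $k_t$ given by their proof is at least exponential in $t$. The best lower bound on the exponent that we are aware of is $\Omega(\log t)$, and it comes from graphs of bounded cliquewidth~\cite{BP}; see also~\cite{NORS}.

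We narrow this gap to an additive $1$.

\begin{theorem}\label{thm:tww}
Let $G$ be a graph of twin-width at most $t$ and clique number $\omega$. Then the edges of $G$ can be partitioned into at most $t+1$ comparability graphs, and
\[\chi(G)\leq \omega^{t+1}.\]
\end{theorem}

\begin{theorem}\label{thm:lower}
For all integers $t,\omega\geq 1$ there is a graph $G$ of twin-width at most $t$ and clique number $\omega$ such that
\[\chi(G)\geq \binom{\omega+t-1}{t}\geq \frac{\omega^t}{t!}.\]
Moreover, $G$ has cliquewidth at most $2t$, and $\mw_r(G)\leq 4t$ for every $r$.
\end{theorem}

For fixed $\omega$, the bound in Theorem~\ref{thm:lower} grows like $t^{\omega-1}$. So the bound $(t+2)^{\omega-1}$ of~\cite{tww3} is also tight, up to a factor depending only on $\omega$.

Less was known about merge-width. Bonamy and Geniet~\cite{BG} proved that $\mw_2(G)\leq k$ implies $\chi(G)\leq (\omega+1)!\,k^{2\omega-2}$. Dreier and Toru\'nczyk~\cite{DT} asked whether classes of bounded merge-width are polynomially $\chi$-bounded, and this is stated as a conjecture in~\cite{BG}. We confirm the conjecture, with an exponent that is optimal up to a constant factor by Theorem~\ref{thm:lower}.

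\begin{theorem}\label{thm:mw}
Let $G$ be a graph with $\mw_2(G)\leq k$ and clique number $\omega$. Then the edges of $G$ can be partitioned into at most $2k$ comparability graphs, and $\chi(G)\leq \omega^{2k}$.
\end{theorem}

Bonamy and Geniet~\cite{BG} also asked whether a bound on $\mw_1$ is enough for $\chi$-boundedness; see also~\cite{BDD}. It is not, so the radius in Theorem~\ref{thm:mw} is the smallest possible.

\begin{theorem}\label{thm:radius1}
There are triangle-free graphs $G$ with $\mw_1(G)\leq 4$ and arbitrarily large chromatic number.
\end{theorem}

For cliquewidth we get the following bound. By Theorem~\ref{thm:lower}, its exponent cannot be lowered below $\lfloor k/2\rfloor$.

\begin{theorem}\label{thm:cw}
Every graph $G$ of cliquewidth at most $k$ and clique number $\omega$ has $\chi(G)\leq \omega^{k-1}$.
\end{theorem}

We close the introduction by comparing our approach with the earlier ones. The proofs in~\cite{PS,BT} use induction on the size of an excluded almost mixed minor in the adjacency matrix. At each level of this induction, Bourneuf and Thomass\'e split the edges in two according to the parity of the depth in a decomposition tree. Each half is obtained from simpler graphs by substitution, so a theorem of Chudnovsky et al.~\cite{CPST} applies to it. Every level multiplies the exponent.

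We keep from~\cite{BT} the idea of splitting the edges along a tree into graphs built by substitution, but we do the splitting only once, on the tree of the contraction sequence itself. There are two observations.
\begin{itemize}
\item Each node of the tree defines a bipartite graph between its two children. Among the bipartite graphs defined by the proper ancestors of a node $Z$, at most $t$ distinguish two vertices of $Z$. So $t+1$ labels can be assigned greedily so that each node differs from all such ancestors.
\item The union of the bipartite graphs with any one label has a transitive orientation, and is therefore $\omega$-colorable.
\end{itemize}
For merge-width the tree has to be chosen with more care, and there we use two ideas from~\cite{BG}, which are pointed out in Section~\ref{sec:merge}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and have at least one vertex. We write $[s]$ for $\{1,\ldots,s\}$, with $[0]=\emptyset$. The twin-width and the cliquewidth of $G$ are denoted by $\tww(G)$ and $\cw(G)$.

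\paragraph*{Pure pairs.}
Two disjoint vertex sets are \emph{complete} if all edges between them are present, and \emph{anti-complete} if none is. In these two cases they form a \emph{pure} pair, and otherwise an \emph{impure} one. A vertex $u\notin Z$ is \emph{mixed on} a set $Z$ if it has both a neighbor and a non-neighbor in $Z$.

\paragraph*{Twin-width.}
A \emph{contraction sequence} of $G$ is a sequence $\Pc_1,\ldots,\Pc_n$ of partitions of $V(G)$ that starts with the partition into singletons and ends with $\{V(G)\}$, where each $\Pc_{i+1}$ arises from $\Pc_i$ by \emph{contracting} two parts, that is, replacing them with their union. It has \emph{width} at most $t$ if, in every $\Pc_i$, each part forms an impure pair with at most $t$ other parts. The minimum width of a contraction sequence of $G$ is $\tww(G)$.

\paragraph*{Merge-width.}
For vertex sets $A,B$, let $AB$ be the set of unordered pairs $ab$ with $a\in A$, $b\in B$, and $a\neq b$.

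\begin{definition}[\cite{DT}]
A \emph{merge sequence} of $G$ is a sequence $(\Pc_1,R_1),\ldots,(\Pc_m,R_m)$ such that:
\begin{enumerate}[label=\textup{(M\arabic*)},nosep,leftmargin=3em]
\item $\Pc_1,\ldots,\Pc_m$ are partitions of $V(G)$, where $\Pc_1$ consists of singletons, $\Pc_m=\{V(G)\}$, and every part of $\Pc_{i+1}$ is a union of parts of $\Pc_i$;
\item $R_1\subseteq\ldots\subseteq R_m\subseteq\binom{V(G)}{2}$; and
\item\label{m:hom} for every $i$ and all $A,B\in\Pc_i$, possibly equal, the pairs in $AB\setminus R_i$ are either all edges or all non-edges of $G$.
\end{enumerate}
Its \emph{radius-$r$ width} is at most $k$ if, for every $i<m$, every ball of radius $r$ in the graph $(V(G),R_{i+1})$ meets at most $k$ parts of $\Pc_i$. The \emph{radius-$r$ merge-width} $\mw_r(G)$ is the minimum radius-$r$ width of a merge sequence of $G$.
\end{definition}

\paragraph*{Cliquewidth.}
A \emph{$k$-expression} builds a graph with vertex labels in $[k]$ using four operations: creating a labeled vertex, taking the disjoint union of two graphs, adding all edges between two distinct labels, and renaming one label to another. The least $k$ for which some $k$-expression builds $G$ is $\cw(G)$. A \emph{label class} of a subexpression $e$ is a non-empty set consisting of all vertices with a given label in the graph built by $e$. The vertices of a label class share a label in all later operations. So no edge is later added between them, and they have the same neighbors among the vertices created outside $e$. We always assume that an expression ends by renaming all labels to one, so that $V(G)$ is a label class.

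\paragraph*{Comparability graphs.}
An \emph{order in $G$} is an irreflexive and transitive relation $\prec$ on $V(G)$ such that $u\prec v$ implies $uv\in E(G)$. It \emph{covers} the edges $uv$ with $u\prec v$; by definition, these edges form a \emph{comparability graph}. Let $\pi(G)$ be the least number of orders in $G$ that together cover every edge exactly once. The following is the standard argument of Mirsky~\cite{Mirsky}.

\begin{lemma}\label{lem:mirsky}
Every graph $G$ satisfies $\chi(G)\leq\omega(G)^{\pi(G)}$.
\end{lemma}
\begin{proof}
Let $\prec_1,\ldots,\prec_s$ be orders in $G$ covering all edges, and let $h_a(v)$ be the largest size of a $\prec_a$-chain with maximum $v$. Chains are cliques, so $h_a(v)\in[\omega(G)]$. If $u\prec_a v$, then $h_a(u)<h_a(v)$. Hence $v\mapsto(h_1(v),\ldots,h_s(v))$ is a proper coloring.
\end{proof}

\section{Obtaining the partition}\label{sec:upper}

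The goal of this section is to bound $\pi(G)$ in terms of the three width parameters. Section~\ref{sec:main} gives a lemma that assembles many local orders into few global ones, and the remaining subsections apply it.

\subsection{The main lemma}\label{sec:main}

A \emph{hierarchy} on $G$ is a family $\Fc$ of non-empty subsets of $V(G)$ that contains $V(G)$ and all singletons, and in which any two sets are disjoint or nested. A member $X$ of $\Fc$ is \emph{inner} if $|X|\geq 2$. Its \emph{children} are then the maximal members of $\Fc$ properly contained in $X$; they partition $X$. An edge \emph{belongs to} $X$ if its ends lie in two different children of $X$. Each edge belongs to exactly one inner set, namely the smallest one containing both its ends.

\begin{definition}
An order $\prec$ \emph{splits} a set $Z$ if there are $u\notin Z$ and $z,z'\in Z$ such that either $u\prec z$ and $u\not\prec z'$, or $z\prec u$ and $z'\not\prec u$. We call $u$ a \emph{witness}.
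\end{definition}

\begin{lemma}\label{lem:main}
Let $\Fc$ be a hierarchy on $G$ and let $s\geq 0$ be an integer. For every inner $X\in\Fc$, let $\Sc_X$ be a set of orders in $G$ that together cover each edge belonging to $X$ exactly once, and cover no other edge. For inner $Z\in \Fc$, let $\sigma(Z)$ be the number of orders in $\bigcup_{X\supsetneq Z}\Sc_X$ that split $Z$. If
\[|\Sc_Z|+\sigma(Z)\leq s\qquad\text{for every inner }Z\in\Fc,\]
then $\pi(G)\leq s$.
\end{lemma}
\begin{proof}
Discard the empty orders, so that the sets $\Sc_X$ are pairwise disjoint. Process the inner sets $Z$ by non-increasing size. Give the orders in $\Sc_Z$ pairwise different labels from $[s]$, avoiding the labels of the $\sigma(Z)$ orders in $\bigcup_{X\supsetneq Z}\Sc_X$ that split $Z$. The assumed inequality makes this possible.

For $a\in[s]$, let $\prec_a$ be the union of all orders with label $a$. This relation is irreflexive, and it suffices to show that it is transitive. Suppose that $u\prec v$ and $v\prec' w$, where ${\prec}\in\Sc_X$ and ${\prec'}\in\Sc_Y$ both have label $a$. Then $u,v\in X$ and $v,w\in Y$, so $X$ and $Y$ are nested.
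\begin{itemize}
\item If $X=Y$, then $\prec$ and $\prec'$ are the same order, so $u\prec w$.
\item If $Y\subsetneq X$, then $Y$ lies in the child of $X$ containing $v$, so $u\notin Y$. By the choice of labels, $\prec$ does not split $Y$. Hence $u\prec v$ implies $u\prec w$.
\item If $X\subsetneq Y$, then in the same way $w\notin X$ and $\prec'$ does not split $X$. Hence $v\prec' w$ implies $u\prec' w$.
\end{itemize}
In each case $u\prec_a w$.
\end{proof}

\subsection{Handling contraction sequences and expressions}

Suppose first that every inner set $X$ of a hierarchy has exactly two children, named $X^-$ and $X^+$ arbitrarily. Define
\[u\prec_X v\qquad\text{if and only if}\qquad u\in X^-,\ v\in X^+,\text{ and }uv\in E(G).\]
There are no $u,v,w$ with $u\prec_X v\prec_X w$, so $\prec_X$ is an order. It covers exactly the edges belonging to $X$. For a member $Z\subsetneq X$ of the hierarchy, call the child of $X$ disjoint from $Z$ the \emph{far child} of~$X$. The definitions give the following.
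\begin{itemize}
\item[$(\ast)$] For fixed $Z$, the far children of the sets $X\supsetneq Z$ are pairwise disjoint. If $\prec_X$ splits $Z$, then every witness lies in the far child of $X$ and is mixed on $Z$.
\end{itemize}

\begin{lemma}\label{lem:tww}
If $\tww(G)\leq t$, then $\pi(G)\leq t+1$.
\end{lemma}
\begin{proof}
Take a contraction sequence $\Pc_1,\ldots,\Pc_n$ of width at most $t$, and let $\Fc\coloneqq\Pc_1\cup\ldots\cup\Pc_n$. This is a hierarchy, and the children of an inner set $X$ are the two parts whose contraction created it. Put $\Sc_X\coloneqq\{\prec_X\}$.

Consider an inner set $Z$, say $Z\in\Pc_i$. Every $X\supsetneq Z$ in $\Fc$ is created by contracting two parts of some $\Pc_j$ with $j\geq i$, so its far child is a union of parts of $\Pc_i$. If $\prec_X$ splits $Z$, then by $(\ast)$ one of these parts forms an impure pair with $Z$. Again by $(\ast)$, different sets $X$ yield different parts. Thus $\sigma(Z)\leq t$, and Lemma~\ref{lem:main} applies with $s=t+1$.
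\end{proof}

\begin{lemma}\label{lem:cw}
If $\cw(G)\leq k$, then $\pi(G)\leq k-1$.
\end{lemma}
\begin{proof}
Fix a $k$-expression for $G$. The label classes of all its subexpressions form a hierarchy. For an inner set $X$, let $e_X$ be the smallest subexpression having $X$ as a label class. The last operation of $e_X$ is a disjoint union or a renaming. It merges two label classes, and these are the children of $X$. In the case of a disjoint union, no edge belongs to $X$ and we put $\Sc_X\coloneqq\emptyset$. In the case of a renaming, we put $\Sc_X\coloneqq\{\prec_X\}$.

Consider an inner set $Z$, and let $\ell$ be the number of label classes of $e_Z$. Suppose that $X\supsetneq Z$ arises from a renaming and that $\prec_X$ splits $Z$. A witness is mixed on $Z$, so it is created within $e_Z$ and lies in a label class $Q\neq Z$ of $e_Z$. Since $e_Z$ is a proper subexpression of $e_X$, the whole of $Q$ lies in the far child of $X$. By $(\ast)$, it follows that $\sigma(Z)\leq\ell-1$. We always have $\ell\leq k$, and if $Z$ arises from a renaming, then $\ell\leq k-1$. So $|\Sc_Z|+\sigma(Z)\leq k-1$, and Lemma~\ref{lem:main} applies.
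\end{proof}

\subsection{Handling merge sequences}\label{sec:merge}

In a merge sequence, the vertices mixed on a given part may be spread over arbitrarily many other parts. We therefore keep in the hierarchy only some parts for which this does not happen. The price is that a set may now have many children, and several orders are needed to cover the edges between them.

\begin{lemma}\label{lem:mw}
If $\mw_2(G)\leq k$, then $\pi(G)\leq 2k$.
\end{lemma}
\begin{proof}
We may assume that $G$ has at least two vertices. Among the merge sequences $(\Pc_1,R_1),\ldots,(\Pc_m,R_m)$ of $G$ of radius-$2$ width at most $k$, choose one minimizing $\sum_i|R_i|$. Removing pairs from the sets $R_i$ cannot increase the width; in particular, $R_1=\emptyset$.

Call a set $A$ \emph{active at step $i$}, where $i\in[m-1]$, if $A\in\Pc_i$ and some pair in $R_{i+1}\setminus R_i$ has an end in $A$. Both the use of a minimal sequence and the way in which radius $2$ yields degeneracy, in Claims~\ref{cl:active} and~\ref{cl:degenerate}, are adapted from~\cite{BG}.

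\begin{claim}\label{cl:active}
If $A$ is active at step $i$, then at most $k-1$ other parts of $\Pc_i$ are joined to $A$ by a pair of $R_{i+1}$.
\end{claim}
\begin{proof}
Let $uv\in R_{i+1}\setminus R_i$ with $u\in A$, and let $B$ be the part of $\Pc_i$ containing $v$. We first show that $AB\subseteq R_{i+1}$. Suppose that $u'v'\in AB\setminus R_{i+1}$. Neither $uv$ nor $u'v'$ lies in $R_i$, so by~\ref{m:hom} they are both edges or both non-edges. They also join the same parts of $\Pc_{i+1}$. Hence removing $uv$ from $R_{i+1}$ leaves a merge sequence, contrary to minimality.

So in $(V(G),R_{i+1})$, every vertex of $A$ is at distance at most $1$ from $v$. The ball of radius $2$ around $v$ then meets $A$ and all parts joined to $A$, and it meets at most $k$ parts of $\Pc_i$.
\cqed\end{proof}

\paragraph*{Forming the hierarchy.}
Let $\Fc$ consist of $V(G)$, all singletons, and all sets that are active at some step. Each of these sets is a part of some $\Pc_i$, so $\Fc$ is a hierarchy. For $C\in\Fc\setminus\{V(G)\}$, let $\tau(C)$ be the last step at which $C$ is active. If there is none, which is possible only for a singleton, put $\tau(C)\coloneqq 0$. We record two facts about such a set $C$ and a step $i\geq 1$.
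\begin{enumerate}[label=(\alph*)]
\item\label{f:union} If $\tau(C)\geq i$, then $C$ is a union of parts of $\Pc_i$. Indeed, $C\in\Pc_{\tau(C)}$.
\item\label{f:mono} If some $A\subseteq C$ is active at step $i$, then $\tau(C)\geq i$. This is clear if $A=C$. Otherwise $C$ is not a singleton, so $C\in\Pc_{\tau(C)}$; as $C$ properly contains a part of $\Pc_i$, we get $\tau(C)>i$.
\end{enumerate}

Fix an inner set $X$, and let $b(X)$ be the least $i$ with $X\in\Pc_i$. List the children of $X$ by non-decreasing value of $\tau$, breaking ties arbitrarily. The words \emph{earlier} and \emph{later} refer to this list. Call two children \emph{linked} if some pair of $R_{b(X)}$ joins them.

\begin{claim}\label{cl:degenerate}
Every child $C$ of $X$ is linked to at most $k-1$ later children.
\end{claim}
\begin{proof}
Consider a pair $uv\in R_{b(X)}$ with $u\in C$. It lies in $R_{i+1}\setminus R_i$ for some $i<b(X)$. The part $A$ of $\Pc_i$ containing $u$ is active at step $i$ and is a proper subset of $X$, so $A\subseteq C$. By~\ref{f:mono}, we have $\tau(C)\geq i\geq 1$, and thus $uv\in R_{\tau(C)+1}$.

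So if $C$ is linked to any child, then $C$ is active at step $\tau(C)$, and all pairs linking it to other children lie in $R_{\tau(C)+1}$. By~\ref{f:union}, every later child is a union of parts of $\Pc_{\tau(C)}$. Now apply Claim~\ref{cl:active}.
\cqed\end{proof}

\paragraph*{Forming the orders.}
By Claim~\ref{cl:degenerate}, going from the last child of $X$ to the first, we can give each child $C$ a color $c(C)\in[k]$ so that linked children get different colors. For an edge $uv$ with $u\in C$ and $v\in C'$, where the child $C$ is earlier than the child $C'$, put
\[
u\prec_{X,j}v,\qquad\text{where}\qquad j=\begin{cases}0&\text{if }c(C)=c(C'),\\ c(C')&\text{otherwise.}\end{cases}
\]
For $j\in[k]$, the relation $\prec_{X,j}$ leads from children not colored $j$ to children colored $j$, so it is vacuously transitive. Suppose now that $u\prec_{X,0}v\prec_{X,0}w$. Then $u,v,w$ lie in three children of the same color, listed in this order. No two of these children are linked, so $uv,uw\in XX\setminus R_{b(X)}$. As $uv$ is an edge, so is $uw$ by~\ref{m:hom}, and therefore $u\prec_{X,0}w$.

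Thus $\Sc_X\coloneqq\{\prec_{X,0},\ldots,\prec_{X,k}\}$ is a set of at most $k+1$ orders, which cover each edge belonging to $X$ exactly once and cover no other edge.

\begin{claim}\label{cl:split}
For every inner $Z\in\Fc$ we have $\sigma(Z)\leq k-1$.
\end{claim}
\begin{proof}
We may assume that $Z\neq V(G)$, so $Z$ is active at some step $i$. Suppose that $\prec_{X,j}$ splits $Z$ with witness $u$, where $X\supsetneq Z$. Let $C$ be the child of $X$ containing $Z$. Then $u$ lies in another child $C'$ of $X$.

All edges between $C$ and $C'$ are covered by the same order and in the same direction, so $u$ is mixed on $Z$. By~\ref{m:hom}, there is $z\in Z$ with $uz\in R_i$. This has two consequences. First, the part $Q$ of $\Pc_i$ containing $u$ is one of the at most $k-1$ parts given by Claim~\ref{cl:active} for $Z$. Second, since $i<b(X)$, the children $C$ and $C'$ are linked. So their colors differ, and $j$ is the color of the later one.

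It remains to check that $Q$ determines $X$ and $j$. Every member of $\Fc$ containing $Z$ is a union of parts of $\Pc_i$. So $X$ is the smallest member of $\Fc$ containing $Z\cup Q$, and hence $Q$ determines $X$ and $C$. Next, $\tau(C)\geq i$ by~\ref{f:mono}, so by~\ref{f:union} every child later than $C$ is a union of parts of $\Pc_i$. If $Q$ is contained in such a child, then this child is $C'$ and $j$ is its color. Otherwise $Q$ is disjoint from all these children, so $C'$ is earlier than $C$ and $j=c(C)$.
\cqed\end{proof}

By Claim~\ref{cl:split}, Lemma~\ref{lem:main} applies with $s=(k+1)+(k-1)=2k$.
\end{proof}

\section{Forcing many colors}\label{sec:lower}

We turn to the two constructions behind Theorems~\ref{thm:lower} and~\ref{thm:radius1}.

\subsection{Adding chromatic numbers}

The first construction is a variant of those of Zykov graphs~\cite{Zykov} and twincut graphs~\cite{twincut}. In a twincut graph, one new vertex is attached to every branch of a tree of smaller graphs. We attach a whole graph instead.

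Let $A$ and $B$ be graphs. We define graphs $H_0,H_1,\ldots$, each with its vertex set divided into two sets $L$ and $I$. Let $H_0\coloneqq B$, with $L=V(B)$ and $I=\emptyset$. To build $H_{h+1}$, take a copy of $A$, called the \emph{top copy}. For each of its vertices $v$, take a separate copy $H^v$ of $H_h$, with sets $L_v$ and~$I_v$, and make $v$ adjacent to all of $L_v$. Put
\[L\coloneqq\bigcup_{v\in V(A)}L_v\qquad\text{and}\qquad I\coloneqq V(A)\cup\bigcup_{v\in V(A)}I_v.\]
Finally, let $A\star B\coloneqq H_{\chi(A)}$.

\begin{lemma}\label{lem:star-chi}
We have $\omega(A\star B)\leq\max(\omega(A),\omega(B)+1)$ and $\chi(A\star B)\geq\chi(A)+\chi(B)$.
\end{lemma}
\begin{proof}
In $H_h$, the set $I$ induces a disjoint union of copies of $A$, and $L$ induces a disjoint union of copies of $B$. All vertices in one of these copies of $B$ have the same $h$ neighbors in $I$. These neighbors lie in different copies of $A$, so they are pairwise non-adjacent. This gives the bound on the clique number.

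For the chromatic number, we show the following by induction on $h$. For every proper coloring of $H_h$ and every set $S$ of colors with $|S|+h\leq\chi(A)$, there is a copy of $B$ whose $h$ neighbors in $I$ have distinct colors outside $S$. This is trivial for $h=0$. For $h\geq 1$ we have $|S|<\chi(A)$, so some vertex $v$ of the top copy has a color outside $S$. Add this color to $S$ and apply the induction hypothesis to $H^v$.

For $h=\chi(A)$ and $S=\emptyset$, we obtain a copy of $B$ that is complete to a set of vertices carrying $\chi(A)$ colors. This copy uses at least $\chi(B)$ further colors.
\end{proof}

\begin{lemma}\label{lem:star-tww}
We have $\tww(A\star B)\leq\max(\tww(A)+1,\tww(B),3)$. If $A$ is a complete graph, then $\tww(A\star B)\leq\max(\tww(B),2)$.
\end{lemma}
\begin{proof}
Let $d$ be the claimed bound. We show by induction on $h$ that the singletons of $H_h$ can be contracted to the partition $\{L,I\}$ with no part ever lying in more than $d$ impure pairs. Empty sets, and contractions involving them, are ignored throughout. One last contraction then finishes the sequence. The case $h=0$ holds because $d\geq\tww(B)$.

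In $H_{h+1}$, first contract each $H^v$ to $\{L_v,I_v\}$. Every part that arises lies within $L_v$ or within~$I_v$. So it is complete or anti-complete to $\{v\}$, and anti-complete to all other parts outside $H^v$. Hence the bound $d$ is respected.

Next, follow an optimal contraction sequence of the top copy of $A$. For $X\subseteq V(A)$, write $L_X\coloneqq\bigcup_{v\in X}L_v$ and $I_X\coloneqq\bigcup_{v\in X}I_v$. We maintain the partition consisting of the \emph{top part} $X$, the \emph{$L$-part} $L_X$, and the \emph{$I$-part} $I_X$, for each current part $X$ of $V(A)$. Apart from pairs of top parts, only the pairs $X,L_X$ and $L_X,I_X$ can be impure.

To simulate the contraction of $X$ and $Y$, contract $I_X$ with $I_Y$, then $L_X$ with $L_Y$, and then $X$ with $Y$. At every moment:
\begin{itemize}[nosep]
\item a top part forms impure pairs with at most $\tww(A)$ top parts and one $L$-part;
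\item an $L$-part forms impure pairs with at most two top parts and one $I$-part; and
\item an $I$-part forms impure pairs with at most two $L$-parts.
\end{itemize}
If $A$ is complete, we instead contract $X$ with $Y$, then $I_X$ with $I_Y$, and then $L_X$ with $L_Y$. Now a top part or an $I$-part forms impure pairs only with at most two $L$-parts, and an $L$-part only with at most one top part and one $I$-part.

In both cases we arrive at the parts $V(A)$, $L_{V(A)}$, $I_{V(A)}$. Contracting $V(A)$ with $I_{V(A)}$ gives $\{L,I\}$.
\end{proof}

\begin{lemma}\label{lem:star-cw}
We have $\cw(A\star B)\leq\max(\cw(A)+2,\cw(B))$.
\end{lemma}
\begin{proof}
By induction on $h$, we build $H_h$ with this many labels so that $L$ ends with label $1$ and $I$ with label $2$. For $h=0$, build $B$ and rename all labels to $1$. For $H_{h+1}$, take an expression for $A$ using the labels $3,\ldots,\cw(A)+2$. Wherever it creates a vertex $v$ with label $a$, take instead the disjoint union of this vertex with $H_h$, and add all edges between the labels $a$ and $1$. The remaining operations do not involve the labels $1$ and $2$. At the end, rename all labels larger than $2$ to $2$.
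\end{proof}

To pass to merge-width, we need a quantitative form of the known fact~\cite{DT} that bounded cliquewidth implies bounded merge-width.

\begin{lemma}\label{lem:cw-mw}
For every graph $G$ and every $r$, we have $\mw_r(G)\leq 2\cw(G)$.
\end{lemma}
\begin{proof}
Take a $k$-expression for $G$. Create all vertices first, and then evaluate the other operations one at a time, bottom-up. At stage $i$, call the vertex sets of the maximal evaluated subexpressions \emph{blocks}. Let $\Pc_i$ consist of the label classes of these subexpressions, and let $R_i$ consist of all pairs within a block. Label classes in different blocks form pure pairs in $G$, so this is a merge sequence. A ball in $(V(G),R_{i+1})$ lies within one block of stage $i+1$. This block is a union of at most two blocks of stage $i$, and hence of at most $2k$ parts of $\Pc_i$.
\end{proof}

\subsection{Passing to radius one}

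The second construction combines two classical ideas: the strategy that forces many colors in the on-line coloring of forests (see~\cite{GL}), and the arc graph of a digraph~\cite{HE}.

Fix an integer $q\geq 2$ and let $N\coloneqq 2^q-1$. Call a sequence $(S_1,\ldots,S_\ell)$ \emph{valid} if $\ell\leq N$, the sets $S_j$ are pairwise disjoint, and $S_j\subseteq[j-1]$ for every $j$. Let $T$ be the rooted tree whose nodes are the non-empty valid sequences, where the ancestors of a node are its non-empty prefixes. Let $D$ be the digraph on the nodes of $T$ with an arc from $(S_1,\ldots,S_\ell)$ to $(S_1,\ldots,S_j)$ for each $j\in S_\ell$. Then:
\begin{enumerate}[label=(D\arabic*),leftmargin=3em]
\item\label{d:up} every arc leads from a node to a proper ancestor; and
\item\label{d:once} every node has at most one in-neighbor on any path of $T$ starting at the root.
\end{enumerate}
The second property holds because the terms of a valid sequence are disjoint.

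Let $J_q$ be the graph whose vertices are the arcs of $D$, and whose edges are all pairs of arcs of the form $\{(x,y),(y,z)\}$.

\begin{lemma}\label{lem:arc-chi}
The graph $J_q$ is triangle-free, and $\chi(J_q)\geq\log_2 q$.
\end{lemma}
\begin{proof}
Orient each edge of $J_q$ from $(x,y)$ to $(y,z)$. This orientation is acyclic by~\ref{d:up}. So a triangle would consist of arcs $(x,y),(y,z),(z,w)$, with an edge oriented from $(x,y)$ to $(z,w)$. This forces $y=z$, which is impossible.

We next show that every proper coloring of the graph underlying $D$ uses at least $q$ colors. Fix such a coloring. In a valid sequence, the \emph{color} of a position $j$ is the color of the prefix of length $j$. The position is \emph{free} if it belongs to no term of the sequence. We prove the following by induction on $p$:
\begin{quote}
Every valid sequence of length at most $N-(2^p-1)$ has a valid extension by $2^p-1$ terms, such that the new terms contain only new positions, and some $p$ new positions are free and have distinct colors.
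\end{quote}
This is trivial for $p=0$. To pass from $p$ to $p+1$, apply the hypothesis twice in a row. This gives disjoint sets $F$ and $F'$, each consisting of $p$ free positions with distinct colors. If $F$ and $F'$ carry different sets of colors, then $F\cup F'$ carries at least $p+1$ colors, and we append the term~$\emptyset$. Otherwise we append the term $F'$. The last position then has a color that does not appear on~$F'$, and so does not appear on $F$. Together with $F$, it gives $p+1$ free positions with distinct colors. In both cases we added $2^{p+1}-1$ terms, which completes the induction. Taking $p=q$ and the empty sequence, we find $q$ distinct colors.

Finally, given a proper coloring of $J_q$, assign to every node of $D$ the set of colors of the arcs leaving it. For an arc $(x,y)$, the color of this arc lies in the set of $x$ but not in the set of $y$. So the sets color $D$ properly, and $2^{\chi(J_q)}\geq q$.
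\end{proof}

\begin{lemma}\label{lem:arc-mw}
We have $\mw_1(J_q)\leq 4$.
\end{lemma}
\begin{proof}
For a node $x$, let $V_x$ be the set of arcs leaving $x$. Run a depth-first search of $T$ from the root. A node is \emph{new} until the search enters it, then \emph{open}, and \emph{closed} once the search has finished its subtree. At time $1$ all nodes are new, and each step changes the state of one node. At time $i$, let $\Pc_i$ consist of the following sets, with empty ones omitted:
\begin{itemize}[nosep]
\item the singleton of each arc leaving a new node;
\item the set $V_x$ for each open node $x$; and
\item the set $W_i$ of all arcs leaving closed nodes.
\end{itemize}
Let $R_i$ be the set of those edges $\{(x,y),(y,z)\}$ of $J_q$ for which $x$ is not new at time $i$.

The partitions get coarser, from singletons to a single part, and the sets $R_i$ grow. To verify~\ref{m:hom}, consider an edge $\{(x,y),(y,z)\}$ outside $R_i$. Then $x$ is new, so $(x,y)$ forms a singleton part. The ancestor $y$ of $x$ cannot be closed, so the part containing $(y,z)$ is a subset of~$V_y$. These two parts are therefore distinct and complete to each other. Hence we have a merge sequence.

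Now fix a step from time $i$ to time $i+1$, and a vertex $(y,z)$ of $J_q$. Its neighbors with respect to $R_{i+1}$ are of two kinds.
\begin{itemize}
\item Arcs in $V_z$. These occur only if $y$ is not new at time $i+1$. Its proper ancestor $z$ is then not new at time $i$, so $V_z$ lies within one part of $\Pc_i$.
\item Arcs $(x,y)$ where $x$ is not new at time $i+1$. If $x$ is closed at time $i$, then the arc lies in~$W_i$. Otherwise $x$ is open at time $i$ or at time $i+1$. All such nodes lie on one path starting at the root, so by~\ref{d:once} this accounts for at most one arc.
\end{itemize}
Counting also the part of $(y,z)$ itself, the ball of radius $1$ around $(y,z)$ meets at most four parts of $\Pc_i$.
\end{proof}

\section{Wrapping up the proofs}

Theorems~\ref{thm:tww}, \ref{thm:mw}, and~\ref{thm:cw} follow by combining Lemma~\ref{lem:mirsky} with Lemmas~\ref{lem:tww}, \ref{lem:mw}, and~\ref{lem:cw}, respectively. Theorem~\ref{thm:radius1} follows from Lemmas~\ref{lem:arc-chi} and~\ref{lem:arc-mw}. It remains to iterate the operation~$\star$.

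\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Define
\[G_{1,\omega}\coloneqq K_\omega,\qquad G_{t,1}\coloneqq K_1,\qquad G_{t,\omega}\coloneqq G_{t-1,\omega}\star G_{t,\omega-1}\quad\text{for }t,\omega\geq 2.\]
We check by induction on $t+\omega$ that $G_{t,\omega}$ has the required clique number, chromatic number, twin-width, and cliquewidth. If $t=1$ or $\omega=1$, this holds because complete graphs have twin-width $0$ and cliquewidth at most $2$.

Let $t,\omega\geq 2$. The graph $G_{t,\omega}$ contains $G_{t-1,\omega}$, so by Lemma~\ref{lem:star-chi} its clique number is exactly~$\omega$. By the same lemma,
\[\chi(G_{t,\omega})\geq\binom{\omega+t-2}{t-1}+\binom{\omega+t-2}{t}=\binom{\omega+t-1}{t}.\]
The bound $\tww(G_{t,\omega})\leq t$ follows from the second statement of Lemma~\ref{lem:star-tww} when $t=2$, and from the first when $t\geq 3$. Lemma~\ref{lem:star-cw} gives $\cw(G_{t,\omega})\leq 2t$, which completes the induction. Finally, $\mw_r(G_{t,\omega})\leq 4t$ by Lemma~\ref{lem:cw-mw}.
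\end{proof}

Let $d(t)$ be the infimum of the reals $d$ such that graphs of twin-width at most $t$ satisfy $\chi=O(\omega^d)$. Theorems~\ref{thm:tww} and~\ref{thm:lower} show that
\[t\leq d(t)\leq t+1.\]
Both ends of this range occur: $d(0)=d(1)=1$, because graphs of twin-width at most $1$ are permutation graphs~\cite{tww-one}, and hence perfect. We do not know the exact value of $d(t)$ for $t\geq 2$.

\begin{thebibliography}{99}

\bibitem{tww-one}
J.~Ahn, H.~Jacob, N.~K\"ohler, C.~Paul, A.~Reinald, and S.~Wiederrecht.
Twin-width one.
In \emph{STACS 2025}.

\bibitem{BG}
M.~Bonamy and C.~Geniet.
$\chi$-boundedness and neighbourhood complexity of bounded merge-width graphs.
arXiv:2504.08266, 2025.

\bibitem{BP}
M.~Bonamy and M.~Pilipczuk.
Graphs of bounded cliquewidth are polynomially $\chi$-bounded.
\emph{Advances in Combinatorics}, 2020. arXiv:1910.00697.

\bibitem{twincut}
\'E.~Bonnet, R.~Bourneuf, J.~Duron, C.~Geniet, S.~Thomass\'e, and N.~Trotignon.
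A tamed family of triangle-free graphs with unbounded chromatic number.
arXiv:2304.04296, 2023.

\bibitem{BDD}
\'E.~Bonnet, M.~Dumas, and J.~Duron.
Independent set hardness in graphs of bounded twin-width and low-radius merge-width.
arXiv:2607.00244, 2026.

\bibitem{tww3}
\'E.~Bonnet, C.~Geniet, E.~J. Kim, S.~Thomass\'e, and R.~Watrigant.
Twin-width III: Max Independent Set, Min Dominating Set, and Coloring.
In \emph{ICALP 2021}.

\bibitem{tww1}
\'E.~Bonnet, E.~J. Kim, S.~Thomass\'e, and R.~Watrigant.
Twin-width I: Tractable FO model checking.
\emph{Journal of the ACM}, 69(1), 2022.

\bibitem{BT}
R.~Bourneuf and S.~Thomass\'e.
Bounded twin-width graphs are polynomially $\chi$-bounded.
\emph{Advances in Combinatorics}, 2025:2. arXiv:2303.11231.

\bibitem{CPST}
M.~Chudnovsky, I.~Penev, A.~Scott, and N.~Trotignon.
Substitution and $\chi$-boundedness.
\emph{Journal of Combinatorial Theory, Series B}, 103(5):567--586, 2013.

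\bibitem{DT}
J.~Dreier and S.~Toru\'nczyk.
Merge-width and first-order model checking.
In \emph{STOC 2025}, pages 1944--1955.

\bibitem{GL}
A.~Gy\'arf\'as and J.~Lehel.
On-line and first fit colorings of graphs.
\emph{Journal of Graph Theory}, 12(2):217--227, 1988.

\bibitem{HE}
C.~C. Harner and R.~C. Entringer.
Arc colorings of digraphs.
\emph{Journal of Combinatorial Theory, Series B}, 13(3):219--225, 1972.

\bibitem{Mirsky}
L.~Mirsky.
A dual of Dilworth's decomposition theorem.
\emph{American Mathematical Monthly}, 78(8):876--877, 1971.

\bibitem{NORS}
J.~Ne\v{s}et\v{r}il, P.~Ossona de Mendez, R.~Rabinovich, and S.~Siebertz.
Classes of graphs with low complexity: the case of classes with bounded linear rankwidth.
arXiv:1909.01564, 2019.

\bibitem{PS}
M.~Pilipczuk and M.~Soko\l{}owski.
Graphs of bounded twin-width are quasi-polynomially $\chi$-bounded.
\emph{Journal of Combinatorial Theory, Series B}, 161:382--406, 2023. arXiv:2202.07608.

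\bibitem{Zykov}
A.~A. Zykov.
On some properties of linear complexes.
\emph{Matematicheskii Sbornik}, 24(66):163--188, 1949.

\end{thebibliography}

\end{document}
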